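# The projective Wermer theorem: a proof of the Harvey–Lawson conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harvey and Lawson conjectured that the projective hull of a real analytic curve $\gamma\subset\mathbb P^n$ is a complex curve outside $\gamma$, and that the extremal function is bounded on the hull. We prove both conjectures. The result holds for every compact subset of a locally closed complex curve in any compact complex manifold, and it gives the hull and the extremal function explicitly. The main tool is a new local theorem: truncating the Lelong numbers of a positive current of bidimension $(1,1)$ preserves the inequality $dd^cT\le0$.

## 1. Introduction

Wermer [We] proved that the polynomial hull of a real analytic closed curve $\gamma\subset\mathbb C^n$ is a complex curve outside $\gamma$. Harvey and Lawson [HL1] introduced the projective hull in order to extend this theorem to $\mathbb P^n$. For compact $K\subset\mathbb P^n$, let $C_K(x)\in[1,\infty]$ be the least constant such that
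$$\|s(x)\|\le C_K(x)^d\sup_K\|s\|\qquad\text{for all }d\ge1,\ s\in H^0(\mathbb P^n,\mathcal O(d)).$$
The *projective hull* is $\widehat K=\{C_K<\infty\}$. The set $K$ is *stable* if $C_K$ is bounded on $\widehat K$.

**Conjecture** ([HLW, Conjecture 1.1], [HL2, Conjecture A]). If $\gamma\subset\mathbb P^n$ is a finite union of simple closed real analytic curves, then $\widehat\gamma\setminus\gamma$ is a one-dimensional analytic subset of $\mathbb P^n\setminus\gamma$, and $\gamma$ is stable.

### Previous results

Harvey and Lawson [HL1] showed that $\widehat\gamma$ has Hausdorff dimension at most two. They obtained analyticity when the closure of $\widehat\gamma$ has finite area near some algebraic hypersurface. Harvey, Lawson and Wermer [HLW] proved analyticity *assuming* stability. To my knowledge these conditional theorems were the best available. Lawson and Wermer [LW] showed that the conjecture fails for a curve that is real analytic except at one point.

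Projective hulls have also been described by sequences of analytic discs, by Lawson–Wermer [LW], Drinovec Drnovšek–Forstnerič [DF] and Magnússon [Ma]. As noted in [DF], limits of these discs may be constant, so they do not produce analytic structure.

### New results

All ambient manifolds have dimension $n\ge2$, and $dd^c=\frac i\pi\partial\bar\partial$. A *curve in* an open set $U$ is a closed complex analytic subset of $U$ of pure dimension one, possibly empty. A compact set $K$ *lies in a complex curve* if it is contained in a curve in some neighbourhood of $K$.

This includes every finite union $K$ of real analytic closed curves and compact arcs. Indeed, let $\Sigma_p$ be the union of the complexified branches of $K$ at $p$. At nearby points $q\in K\setminus\{p\}$, the set $\Sigma_p$ is smooth and has germ $\Sigma_q$. So these germs glue in a neighbourhood of $K$.

Let $X$ be a compact complex manifold with a Hermitian form $\omega$. Put
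$$V_K(x)=\sup\{u(x): u\text{ is }\omega\text{-plurisubharmonic},\ u|_K\le0\},\qquad \widehat K=\{V_K<\infty\}.$$
For $\mathbb P^n$ with the Fubini–Study form, $V_K=\log C_K$ [HL1, Proposition 4.2].

Call an irreducible curve $Y$ in $X\setminus K$ a *filling* of $K$ if it has finite area and its normalization $f:\widetilde Y\to Y$ has Green functions $G_y$, with $dd^cG_y=-\delta_y$. Set
$$\psi_Y(y)=\int_{\widetilde Y}G_y\,f^*\omega .$$
This is finite, because $G_y$ is bounded away from its pole.

**Theorem A.** *Let $X$ be a compact complex manifold, and let the compact set $K\subset X$ lie in a complex curve.*

1. *The hull $\widehat K$ is compact and lies in a complex curve. The set $\widehat K\setminus K$ is a curve of finite area in $X\setminus K$, and its irreducible components are exactly the fillings of $K$.*
2. *The function $V_K$ is bounded on $\widehat K$. For $x\in\widehat K\setminus K$,*
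$$V_K(x)=\min\{\psi_Y(y): Y\text{ a filling},\ y\in\widetilde Y,\ f(y)=x\}.$$

*In particular, both parts of the conjecture hold.*

Theorem A follows from two theorems on currents. From now on, *current* means positive current of bidimension $(1,1)$. If $dd^cT\le0$, Lemma 2.1 gives a canonical decomposition
$$T=\nu[E]+D.$$
Here $E$ is a rectifiable set, $\nu$ is the Lelong number, and $D$ charges no set of finite Hausdorff measure $\mathcal H^2$. For $c>0$, define the truncation
$$T^{(c)}=\min(\nu,c)[E]+D .$$

**Theorem B.** *On any complex manifold, $dd^cT\le0$ implies $dd^cT^{(c)}\le0$.*

**Theorem C.** *Let $X$ be any complex manifold, and let the compact set $K\subset X$ lie in a complex curve. Let $T$ be a compactly supported current with $dd^cT=0$ on $X\setminus K$. Then there is a curve $A$ of finite area in $X\setminus K$ such that*
$$dd^c(\mathbf 1_{K\cup A}T)=dd^cT\quad\text{on }X .$$

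When $T$ is carried by a smooth curve, Theorem B says that the minimum of a superharmonic function and a constant is superharmonic. The point is that no analytic structure is assumed. This gives a minimum principle for Lelong numbers, and from it the lower density bound needed to produce a curve.

Section 6 contains three applications: a description of the hull by single analytic discs, a projective Alexander–Wermer theorem, and a Siu decomposition without a Kähler hypothesis.

## 2. Preliminaries on currents

In coordinates, $T$ is a positive semidefinite Hermitian matrix of measures $T^{j\bar k}=T\wedge\frac i2dx_j\wedge d\bar x_k$. Its trace is denoted $\|T\|$, and
$$\langle dd^cT,u\rangle=\tfrac2\pi\sum\int u_{j\bar k}\,dT^{j\bar k}.$$
We call $T$ *pluriharmonic* if $dd^cT=0$. Testing with $u=1$ shows that a compactly supported current with $dd^cT\le0$ is pluriharmonic.

Put $\nu(x,r)=\|T\|(B(x,r))/\pi r^2$. If $\lambda=-dd^cT\ge0$, the Lelong–Jensen formula [Sk] gives
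$$\nu(x,r)\le\nu(x,R)+\int\log^+\frac R{|y-x|}\,d\lambda(y),\qquad r<R. \tag{2.1}$$
In particular, for pluriharmonic $T$ the limit $\nu(x)=\lim_{r\to0}\nu(x,r)$ exists everywhere and is finite and upper semicontinuous.

**Lemma 2.1.** *Suppose $dd^cT\le0$.*

(a) *In a chart, the image under $x_j$ of the restriction of $T^{j\bar j}$ to a compact set is absolutely continuous on $\mathbb C$.*

(b) *In a chart, $\nu(x)=\lim_{r\to0}\nu(x,r)$ exists and is finite $\|T\|$-almost everywhere.*

(c) *The set $E=\{0<\nu<\infty\}$ is countably $2$-rectifiable, and its approximate tangent planes are almost everywhere complex lines. Moreover $T=\nu[E]+D$, where $D=\mathbf 1_{\{\nu=0\}}T$ charges no set of finite $\mathcal H^2$ measure.*

A decomposition as in (c) is unique, hence independent of coordinates. It also shows that $\mathbf 1_AT=\nu[A]$ for every curve $A$.

*Proof.* (a) Put $z=x_j$ and $\alpha=z_*(\varphi T^{j\bar j})$, where $\varphi$ is a cutoff function. Testing $dd^cT$ with functions $\varphi\cdot(u\circ z)$ gives
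$$\Delta\alpha=\mu_0+\partial_z\mu_1+\partial_{\bar z}\mu_2$$
with compactly supported finite measures $\mu_i$. Since $\log|z|$ and $1/z$ are locally integrable, $\alpha\in L^1$.

(b) We may assume that $\lambda$ is finite. By (2.1), the limit exists and is finite wherever $\int\log^+|y-x|^{-1}d\lambda(y)<\infty$. Since $|y-x|\ge|y_j-x_j|$, this holds unless $x_j$ belongs to a certain Lebesgue null set. By (a), the exceptional set is null for every $T^{j\bar j}$.

(c) Preiss's theorem [Pr] says that a measure with positive finite $2$-density almost everywhere is rectifiable. Together with the standard density theorems [Mat, Chapter 6], it shows that $E$ is rectifiable, that $\mathbf 1_E\|T\|=\nu\,\mathcal H^2|_E$, and that $D$ has the stated property.

At almost every $x\in E$, the dilations of $T$ about $x$ converge to $\nu(x)\,\Theta\,\mathcal H^2|_\Pi$. Here $\Pi$ is the tangent plane and $\Theta=(dT/d\|T\|)(x)$ is a constant matrix. This limit is pluriharmonic, because $\lambda(\{x\})=0$ for almost every $x$.

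Test the limit with $\varphi\ell^2$, where $\ell$ is real linear and vanishes on $\Pi$. This gives $\sum\Theta^{j\bar k}\ell_j\ell_{\bar k}=0$. Writing $\Theta=\sum v_a\otimes\bar v_a$, we find $\mathbb Cv_a\subset\Pi$. Thus $\Pi$ is a complex line and $\Theta$ is its unit tangent bivector. ∎

The next lemma is a special case of known extension theorems [DEE]. We include a short proof.

**Lemma 2.2.** *Let $\Sigma$ be a curve in $U$, and let $S$ be a current on $U$ with no mass on $\Sigma$. If $dd^cS\le0$ on $U\setminus\Sigma$, then $dd^cS\le0$ on $U$.*

*Proof.* Locally $\Sigma=\{F=0\}$ for a holomorphic map $F$ with $|F|<1$. Choose a smooth convex $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi(0)=1$. The functions $v_k=\chi(k^{-1}\log|F|)$ are smooth and plurisubharmonic, take values in $[0,1]$, and vanish near $\Sigma$. Off $\Sigma$ they tend to $1$ with all derivatives.

Let $\varphi\ge0$ be a test function, so that $|d\varphi|^2\le C\varphi$. Write $(du,dv)$ for the density of $S\wedge du\wedge d^cv$ with respect to $\|S\|$. The density of $S\wedge\big(dd^c(\varphi v_k^2)-v_k^2\,dd^c\varphi\big)$ is at least
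$$4v_k(dv_k,d\varphi)+2\varphi(dv_k,dv_k).$$
By Cauchy–Schwarz this is bounded below uniformly in $k$. It tends to $0$ almost everywhere. Since $\langle S,dd^c(\varphi v_k^2)\rangle\le0$, Fatou's lemma gives $\langle S,dd^c\varphi\rangle\le0$. ∎

We use the following theorem of Dinh and Lawrence [DL]: *if a current $Q$ satisfies $dd^cQ\le0$ and its support has locally finite $\mathcal H^2$ measure, then its support is a curve.*

**Lemma 2.3.** *Let $T$ and $Q$ be pluriharmonic currents, and let $\nu$ be the Lelong number of $T$. If $Q\le T$ is carried by $\{\nu\ge c\}$ for some $c>0$, then $\operatorname{supp}Q$ is a curve and $T\ge c[\operatorname{supp}Q]$.*

*Proof.* In a chart, $\{\nu\ge c\}$ is closed and has locally finite $\mathcal H^2$ measure. Apply the Dinh–Lawrence theorem and Lemma 2.1. ∎

## 3. Proof of Theorem B

We regard $T$ as the generator of a diffusion whose first coordinate is a Brownian motion. Two particles driven by the same noise cannot merge. The diffusion therefore cannot create large atoms in the fibres of the first coordinate, and these atoms turn out to be the Lelong numbers.

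Mollifying a weak solution to obtain a diffusion is a standard device, as in [Fi]. The non-merging estimate is a quantitative form of the fact that conformal martingales do not hit points [GS].

The statement is local. Choose unitary coordinates $x=(z,w)\in\mathbb C\times\mathbb C^{n-1}$ such that $\|T\|\ll T^{1\bar1}$. By Fubini's theorem, almost every choice works. Let $\Omega$ be a relatively compact ball of diameter at most $1$, and put $\rho=\mathbf 1_\Omega T^{1\bar1}$.

We write $dz$ and $|\cdot|$ for Lebesgue measure on $\mathbb C$. By Lemma 2.1(a), $\rho$ disintegrates as
$$\rho=m_z(dw)\,dz .$$

### Step 1. The diffusions

Let $\kappa_\varepsilon$ be a standard mollifier, and set $T_\varepsilon=T*\kappa_\varepsilon+\varepsilon I$. Near $\overline\Omega$ this is a smooth positive definite matrix function with $\sum\partial_j\partial_{\bar k}T_\varepsilon^{j\bar k}\le0$. Put
$$\rho_\varepsilon=T_\varepsilon^{1\bar1},\qquad L_\varepsilon u=\rho_\varepsilon^{-1}\sum T_\varepsilon^{j\bar k}u_{j\bar k}.$$
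We also regard $\rho_\varepsilon$ as a measure on $\Omega$, and write $\|\cdot\|_\varepsilon$ for the norm of $L^1(\rho_\varepsilon)$.

The Cholesky factorization $T_\varepsilon/\rho_\varepsilon=ss^*$ gives a smooth matrix $s$ with first row $(1,0,\dots,0)$. Extend $s$ to a bounded Lipschitz matrix function on $\mathbb C^n$ with the same first row. Let $\beta$ be a Brownian motion in $\mathbb C^n$ with $\mathbb E|\beta^j_t|^2=t$. Using the *same* $\beta$ for all starting points, solve
$$d\xi_t^x=s(\xi_t^x)\,d\beta_t,\qquad \xi_0^x=x,$$
and take a version continuous in $(t,x)$. The first coordinate of $\xi_t^{(z,w)}$ is $z+\beta^1_t$.

Let $\tau^x$ be the exit time from $\Omega$, and put $P_tu(x)=\mathbb E[u(\xi_t^x);\,t<\tau^x]$. These objects depend on $\varepsilon$, but the constants below do not. We need three estimates.

First,
$$\|P_tu\|_\varepsilon\le\|u\|_\varepsilon. \tag{3.1}$$
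It suffices to treat $0\le u\in C_c^\infty(\Omega)$. Then $v=P_tu\ge0$ is smooth on $\overline\Omega$, vanishes on $\partial\Omega$, and solves $\partial_tv=L_\varepsilon v$. Integrating by parts twice gives
$$\frac d{dt}\int_\Omega v\,d\rho_\varepsilon=\int_\Omega v\sum\partial_j\partial_{\bar k}T_\varepsilon^{j\bar k}+\int_{\partial\Omega}a\,\partial_{\mathbf n}v,$$
where $a>0$ and $\mathbf n$ is the outer normal. Both terms are nonpositive, which proves (3.1).

Second, the masses of $T_\varepsilon$ on $\Omega$ are bounded. So Dynkin's formula and (3.1) give, for $\varphi\in C_c^\infty(\Omega)$,
$$\|P_t\varphi-\varphi\|_\varepsilon\le C_\varphi t,\qquad \int\mathbb E|\xi^x_{t\wedge\tau^x}-x|^2\,d\rho_\varepsilon(x)\le Ct. \tag{3.2}$$

Third, for distinct $x,y\in\Omega$ and $0<\delta<1$,
$$\Pr\big(t<\tau^x\wedge\tau^y,\ |\xi^x_t-\xi^y_t|<\delta\big)\le\frac{\log(1/|x-y|)}{\log(1/\delta)}. \tag{3.3}$$
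To see this, let $Z$ be $\xi^x-\xi^y$ stopped at $\tau^x\wedge\tau^y$. It is a stochastic integral of a complex matrix against $d\beta$, and $|Z|\le1$. By Itô's formula, $u(Z)$ is a submartingale for every smooth plurisubharmonic $u$. Approximating $\log|\cdot|$ from above gives
$$\mathbb E\log(1/|Z_t|)\le\log(1/|x-y|).$$
Markov's inequality now yields (3.3).

### Step 2. The atoms of $m_z$ are the Lelong numbers

By Lemma 2.1(c), $\mathbf 1_E\rho=\nu J\,\mathcal H^2|_{E\cap\Omega}$, where $J$ is the Jacobian of $z|_E$. By the area formula, its fibre measures are
$$\sum_{w:\,(z,w)\in E\cap\Omega}\nu(z,w)\,\delta_w. \tag{3.4}$$
We claim that for almost every $z$, the measure $m_z$ has no other atoms.

Suppose otherwise. By Egorov's theorem there are $b>0$ and a compact set $F\subset\Omega$ with $\rho(F)>0$ such that $m_z(\{w\})\ge b$ on $F$, and $\nu(x,r)\to0$ uniformly on $F$. Consequently, uniformly in $x\in F$,
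$$|z(F\cap\overline B(x,r))|\le b^{-1}\rho(\overline B(x,r))=o(r^2). \tag{3.5}$$

For each $t>0$, let $q_t$ be a vague limit point, as $\varepsilon\to0$, of the measures on $\Omega\times\Omega$ given by
$$\Phi\longmapsto\int\mathbb E[\Phi(x,\xi_t^x);\,t<\tau^x]\,d\rho_\varepsilon(x).$$
By (3.1), both marginals of $q_t$ are at most $\rho$. By (3.2), $\int|x-x'|^2dq_t\le Ct$. The density of $\beta_t^1$ is at most $1/\pi t$, so the image of $q_t$ under $(x,x')\mapsto(x,z')$ is at most $\rho(dx)\,dz'/\pi t$. Therefore, for every $R>0$,
$$q_t(F\times F)\le\frac C{R^2}+\frac1{\pi t}\int_F|z(F\cap\overline B(x,R\sqrt t))|\,d\rho(x).$$
By (3.5), $q_t(F\times F)\to0$ as $t\to0$.

On the other hand, take an open set $O$ with $F\subset O\subset\Omega$ and $\rho(O\setminus F)<\rho(F)/4$. Choose $\varphi\in C_c^\infty(O)$ with $\mathbf 1_F\le\varphi\le1$. The marginal bounds and (3.2) give
$$q_t(F\times F)\ge\int\varphi(x)\varphi(x')\,dq_t-2\rho(O\setminus F)\ge\tfrac12\rho(F)-C_\varphi t.$$
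This contradiction proves the claim.

### Step 3. The truncated measure does not grow

Let $g=\min(1,c/\nu)$, with $g=1$ where $\nu=0$. Then $T^{(c)}=gT$. Put
$$\sigma=g\rho=n_z(dw)\,dz.$$
By Step 2, for almost every $z$ all atoms of $n_z$ have mass at most $c$.

Let $\sigma_\varepsilon=\mathbf 1_\Omega(\sigma*\kappa_\varepsilon)$, and define $\sigma_{\varepsilon,t}$ by $\int u\,d\sigma_{\varepsilon,t}=\int P_tu\,d\sigma_\varepsilon$. We have $\sigma_\varepsilon\le\rho_\varepsilon$, so $\sigma_{\varepsilon,t}\le\rho_\varepsilon$ by (3.1). Fix $t>0$, and let $\sigma^t\le\rho$ be a vague limit of $\sigma_{\varepsilon,t}$ in $\Omega$ along a sequence $\varepsilon\to0$. We prove that
$$\sigma^t\le\sigma. \tag{3.6}$$

The main point is the following bound. For every continuous $\phi:\mathbb C\to\mathbb C^{n-1}$ and every open $O\subset\mathbb C$,
$$\sigma^t\{(z,\phi(z)):z\in O\}\le c|O|. \tag{3.7}$$

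To prove it, fix $\eta,\delta\in(0,1)$, and let
$$N=\{(z,w)\in\Omega: z\in O,\ |w-\phi(z)|<\delta/2\}.$$
Put $a_\eta(z)=\sup_wn_z(B(w,\eta))$. This is dominated by the integrable function $z\mapsto\|n_z\|$, the total mass of $n_z$. As $\eta\downarrow0$, it decreases to the mass of the largest atom, which is at most $c$.

Let $n_z^\varepsilon$ be the fibre measures of $\sigma_\varepsilon$, and let $\kappa_\varepsilon'$ be the $z$-marginal of $\kappa_\varepsilon$. Mollification is an average of translations, so
$$\sup_wn_z^\varepsilon(B(w,\eta))\le a(z):=(a_\eta*\kappa'_\varepsilon)(z).$$

For fixed $z$, consider the random set
$$W=\{w:\ t<\tau^{(z,w)},\ \xi_t^{(z,w)}\in N\}$$
and the random numbers
$$M=n_z^\varepsilon(W),\qquad H=(n_z^\varepsilon\otimes n_z^\varepsilon)\{(w,w')\in W^2:|w-w'|\ge\eta\}.$$
Splitting $W^2$ according to whether $|w-w'|<\eta$ gives $M^2\le a(z)M+H$. Also $M=0$ unless $z+\beta_t^1\in O$. Hence
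$$M\le a(z)\,\mathbf 1_O(z+\beta_t^1)+\sqrt H .$$

If $w,w'\in W$, the two endpoints lie in $N$ and have the same first coordinate. Their distance is therefore less than $\delta$. By (3.3),
$$\mathbb EH\le\|n_z^\varepsilon\|^2\,\frac{\log\eta}{\log\delta}.$$
Taking expectations and integrating in $z$, we obtain
$$\sigma_{\varepsilon,t}(N)\le\int(a_\eta*\kappa'_\varepsilon)(z)\,\Pr(z+\beta_t^1\in O)\,dz+C\Big(\frac{\log\eta}{\log\delta}\Big)^{1/2}.$$
Let $\varepsilon\to0$, using that $N$ is open. Then let $\delta\to0$, and finally $\eta\to0$. Since $\int\Pr(z+\beta^1_t\in O)\,dz=|O|$, this proves (3.7).

Now write $\sigma^t=g'\rho$ with $0\le g'\le1$. If (3.6) fails, then $g'\nu>c$ on a subset of $E$ of positive $\rho$ measure. Up to a null set, $E$ is covered by countably many $C^1$ surfaces, and the critical set of $z$ on each of them is $\rho$-null. So this subset contains a compact set $F$, with $\rho(F)>0$, on which $z$ is injective.

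The set $F$ lies in the graph of a continuous function $\phi$. By (3.4), $\sigma^t(F)>c|z(F)|$. This contradicts (3.7) for a suitable open $O\supset z(F)$, and (3.6) follows.

### Step 4. Differentiation at $t=0$

Let $0\le\varphi\in C_c^\infty(\Omega)$. Define $L\varphi\in L^1(\rho)$ by $(L\varphi)\rho=\sum\varphi_{j\bar k}T^{j\bar k}$. We must show that $\int L\varphi\,d\sigma\le0$.

Take $\psi\in C_c^\infty(\Omega)$. The measure $(L_\varepsilon\varphi-\psi)\rho_\varepsilon$ differs from the mollification of $(L\varphi-\psi)\rho$ by $o(1)$ in total variation. Hence
$$\limsup_{\varepsilon\to0}\|L_\varepsilon\varphi-\psi\|_\varepsilon\le\|L\varphi-\psi\|_{L^1(\rho)}.$$
From $P_t\varphi-\varphi=\int_0^tP_rL_\varepsilon\varphi\,dr$, (3.1) and (3.2), we get
$$\|P_t\varphi-\varphi-t\psi\|_\varepsilon\le t\|L_\varepsilon\varphi-\psi\|_\varepsilon+C_\psi t^2 .$$
Integrate against $\sigma_\varepsilon\le\rho_\varepsilon$ and let $\varepsilon\to0$:
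$$t\int\psi\,d\sigma\le\int\varphi\,d(\sigma^t-\sigma)+t\|L\varphi-\psi\|_{L^1(\rho)}+C_\psi t^2 .$$
The first term on the right is nonpositive by (3.6). Divide by $t$, let $t\to0$, and then let $\psi\to L\varphi$ in $L^1(\rho)$. This proves Theorem B. ∎

## 4. Proof of Theorem C

In general, the multiplicity of a pluriharmonic current along a curve is only subharmonic. We first show that it is harmonic when $D=0$.

**Proposition 4.1.** *Let $T=\nu[E]$ be pluriharmonic on $U$, and let $\Sigma$ be a smooth curve in $U$. Then $\mathbf 1_\Sigma T=h[\Sigma]$ with $h$ harmonic.*

*Proof.* Write $T=h[\Sigma]+T'$, where $T'$ has no mass on $\Sigma$. By Lemma 2.2, $\lambda:=-dd^cT'\ge0$. Thus $h$ has a nonnegative subharmonic representative with Riesz measure $\lambda$. In particular, the local logarithmic potentials of $\lambda$ are finite everywhere.

Suppose $\lambda\ne0$, and work over a coordinate disc charged by $\lambda$. By Lusin's theorem, there is a compact set $F$ with $\lambda(F)>0$ on which the potential of $\lambda$ is continuous. Put $\lambda_1=\lambda|_F$. The potentials of $\lambda_1$ and $\lambda-\lambda_1$ are upper semicontinuous, and their sum is continuous on $F$. So each is continuous on $F$. By the continuity principle [Ra, Theorem 3.1.3], the potential $u$ of $\lambda_1$ is continuous everywhere.

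Fix $c>0$. Near any point of the disc, we may add a constant to $u$ so that $0<u<c$. There the current $S=T'+u[\Sigma]$ satisfies
$$dd^cS=\lambda_1-\lambda\le0,\qquad S-S^{(c)}=(\nu-c)^+[E\setminus\Sigma].$$
Theorem B gives
$$dd^c\big((\nu-c)^+[E\setminus\Sigma]\big)\ge\lambda_1-\lambda .$$
This inequality does not involve the added constant. It also holds off $\Sigma$, by Theorem B applied to $T$. So it holds in a neighbourhood of the disc that is independent of $c$. Letting $c\to0$ gives $-\lambda=dd^cT'\ge\lambda_1-\lambda$, a contradiction. ∎

We now prove Theorem C. Let $\Sigma\supset K$ be a curve in an open set $U$. After deleting a discrete set from $U$, we may assume that $\Sigma\setminus K$ is smooth. On $X\setminus K$, write $T=\nu[E]+D$ and form the truncations $T^{(c)}$. Extend $D$ and $T^{(c)}$ by zero across $K$.

**Step 1. Removing $D$.** Since $D=\lim_{c\to0}T^{(c)}$, Theorem B gives $dd^cD\le0$ off $K$. The current $D$ has no mass on $\Sigma$, so Lemma 2.2 gives $dd^cD\le0$ on $X$. As $D$ has compact support, $dd^cD=0$. Replacing $T$ by $T-D$, we may assume $D=0$.

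By Proposition 4.1, $\mathbf 1_{\Sigma\setminus K}T=h[\Sigma\setminus K]$ with $h\ge0$ harmonic. Hence $T'=\mathbf 1_{U\setminus\Sigma}T$ is pluriharmonic on $U\setminus K$.

**Step 2. A flux argument.** Choose $\theta\in C_c^\infty(U)$ with $0\le\theta\le1$ and $\theta=1$ near $K$. Put
$$N=\Sigma\cap\operatorname{supp}\theta,\qquad J=\Sigma\cap\operatorname{supp}d\theta .$$
On each component of $\Sigma\setminus K$, the function $h$ is either positive or identically zero. Since $J$ is a compact subset of $\Sigma\setminus K$, there is $c>0$ such that near each point of $J$, either $h>c$ or $h\equiv0$. Fix this $c$. The superharmonic function $h_c=\min(h,c)$ is then locally constant near $J$.

Consider the compactly supported positive current
$$S=T^{(c)}-\theta h_c[\Sigma\setminus K]$$
and the signed measure $\alpha=h_c\,dd^c\theta\wedge[\Sigma]$, which is supported on $J$. On $\Sigma$ we have $\alpha=d(h_c\,d^c\theta)$, so $\alpha$ has total integral zero.

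On $X\setminus N$, Theorem B gives
$$dd^cS+\alpha=dd^cT^{(c)}\le0.$$
On $U$ we have $S=S'+(1-\theta)h_c[\Sigma\setminus K]$, where $S'=\mathbf 1_{U\setminus\Sigma}T^{(c)}$. Hence
$$dd^cS+\alpha=dd^cS'+(1-\theta)\,dd^ch_c\quad\text{on }U.$$
Both terms on the right are nonpositive, the first by Theorem B and Lemma 2.2.

Thus $dd^cS+\alpha$ is a nonpositive measure on $X$ with total integral zero, and so it vanishes. We conclude that
$$dd^cT^{(c)}=0\ \text{ on }X\setminus N,\qquad dd^cS'=0\ \text{ on }U. \tag{4.1}$$

**Step 3. The curve.** On $X\setminus K$, put
$$Q=T-S=(\nu-c)^+[E]+\theta h_c[\Sigma\setminus K],\qquad A=\operatorname{supp}Q .$$

On $X\setminus N$, the current $Q=T-T^{(c)}$ is pluriharmonic by (4.1), and it is carried by $\{\nu\ge c\}$. By Lemma 2.3, $A\setminus N$ is a curve in $X\setminus N$ with $c[A\setminus N]\le T$. In particular, it has finite area.

On $U\setminus K$ we have
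$$Q=(T'-S')+\big(h-(1-\theta)h_c\big)[\Sigma\setminus K].$$
The first summand is pluriharmonic by (4.1) and is carried by $\{\nu\ge c\}$. So its support is a curve.

Near each $p\in N\setminus K$, the coefficient of the second summand is identically zero if $h(p)=0$. It is strictly positive if $h(p)>0$, because then either $\theta(p)>0$, or $p\in J$ and $h(p)>c$. Thus $A$ is a curve near $p$ as well.

Therefore $A$ is a curve in $X\setminus K$. It has finite area, because $N$ does.

**Step 4. The remainder.** Let $R=T-\mathbf 1_{K\cup A}T$. Lemma 2.2, applied to $A$, gives $dd^cR\le0$ on $X\setminus K$. The set $A$ contains every point of $\Sigma\setminus K$ where $\theta h>0$, so $R$ has no mass on $\Sigma$ near $K$. A second application of Lemma 2.2 gives $dd^cR\le0$ on $X$. Since $R$ has compact support, $dd^cR=0$. ∎

## 5. Proof of Theorem A

Keep $\Sigma\subset U$ as above, with $\Sigma\setminus K$ smooth. We use Bishop's extension theorem [Bi]: *a curve of finite area in the complement of an analytic set has analytic closure.*

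**Lemma 5.1.** *Let $A$ be a curve of finite area in $X\setminus K$. There is a curve $\Sigma^*$, in a neighbourhood of $K\cup A$, that contains $A$ and a neighbourhood of $K$ in $\Sigma$.*

*Proof.* By Bishop's theorem, the closure $A'$ of $(A\cap U)\setminus\Sigma$ in $U$ is a curve. It meets $\Sigma$ in a discrete set. Choose an open set $U_1$ with $K\subset U_1\Subset U$ whose boundary misses $A'\cap\Sigma$.

Near each point of $\Sigma\cap\partial U_1$, the set $A$ is either empty or equal to $\Sigma$. Hence $F=(\Sigma\cap\partial U_1)\setminus A$ is compact. The set $\Sigma^*=A\cup(\Sigma\cap U_1)$ equals $A'\cup\Sigma$ in $U_1$, and equals $A$ near every point outside $U_1\cup F$. So it is a curve in $X\setminus F$. ∎

We also use the duality argument of Duval–Sibony [DS] and Harvey–Lawson [HL1]. Let $\mathcal P_\Lambda$ be the weakly compact convex set of currents with $\langle T,\omega\rangle\le\Lambda$. For a smooth function $u$, let $b(u)$ be the least $b\ge0$ with $dd^cu+b\omega\ge0$. Considering currents supported at one point shows that
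$$\min_{T\in\mathcal P_\Lambda}\langle T,dd^cu\rangle=-\Lambda\,b(u). \tag{5.1}$$

**Step 1. Fillings lie in the hull.** Let $Y$ be a filling, and let $u$ be $\omega$-plurisubharmonic with $u|_K\le0$. The function $u\circ f-\psi_Y$ is subharmonic on $\widetilde Y$, or identically $-\infty$. As $y$ leaves the compact subsets of $\widetilde Y$, the point $f(y)$ approaches $K$, so the upper limit of this function is nonpositive. The maximum principle gives
$$V_K\circ f\le\psi_Y<\infty. \tag{5.2}$$

**Step 2. Every $x\in\widehat K\setminus K$ lies on a filling.** Put $\Lambda=V_K(x)$. There are $T\in\mathcal P_\Lambda$ and a probability measure $\mu$ on $K$ with
$$dd^cT=\mu-\delta_x.$$
Otherwise, the Hahn–Banach theorem and (5.1) would give a smooth $u$ with $u(x)>\max_Ku+\Lambda b(u)$. For $b$ slightly larger than $b(u)$, the function $(u-\max_Ku)/b$ would then contradict the definition of $\Lambda$.

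The set $K\cup\{x\}$ also lies in a complex curve. Apply Theorem C to it, and extend the resulting curve across $x$ by Bishop's theorem. By Lemma 2.1, $T$ has no mass at $x$. We obtain a curve $A_x$ of finite area in $X\setminus K$ with
$$dd^c(\mathbf 1_{A_x}T)=-\delta_x\quad\text{on }X\setminus K.$$

Let $f:\widetilde A_x\to A_x$ be the normalization, and write $\mathbf 1_{A_x}T=f_*(h[\widetilde A_x])$. The function $h\ge0$ is harmonic off a discrete set. So it extends to a superharmonic function with $dd^ch=-\sum a_y\delta_y$, where the sum runs over the poles and $a_y>0$. Pushing forward shows that all poles lie over $x$ and that $\sum a_y=1$.

A component containing a pole $y$ carries a nonconstant positive superharmonic function. It therefore has Green functions, and its image $Y_y$ is a filling. Moreover $h\ge\sum a_yG_y$, so
$$V_K(x)\ge\langle T,\omega\rangle\ge\sum a_y\,\psi_{Y_y}(y).$$
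Together with (5.2), this proves the formula for $V_K$. It also shows that $\widehat K\setminus K$ is the union of the fillings.

**Step 3. The union is a curve of finite area.** Fix an open set $U_0$ with $K\subset U_0\Subset U$. We claim that each filling $Y$ contains a component of $\Sigma\setminus K$ that meets $U_0$.

Suppose not. The current $S=f_*(G_y[\widetilde Y])$ has finite mass and satisfies $dd^cS=-\delta_{f(y)}$ off $K$. Its extension by zero has no mass on $\Sigma\cap U_0$. By Lemma 2.2, $dd^cS\le0$ on the compact manifold $X$. Hence $dd^cS=0$, which is absurd.

Only finitely many components of $\Sigma\setminus K$ meet the compact set $\Sigma\cap\partial U_0$, and each lies in at most one filling. Every other component that meets $U_0$ is contained in $U_0$. It is then itself an irreducible curve in $X\setminus K$.

So all but finitely many fillings are components of $\Sigma\setminus K$ contained in $U_0$. It follows that the union $A$ of all fillings is a curve of finite area in $X\setminus K$. Thus $\widehat K=K\cup A$ is compact, and by Lemma 5.1 it lies in a complex curve $\Sigma^*$.

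**Step 4. Stability.** Let $f:M\to\Sigma^*$ be the normalization. The compact set $f^{-1}(\widehat K)$ meets only finitely many components $M_j$ of $M$. The normalization $\widetilde Y$ of each filling is a component of some $M_j\setminus f^{-1}(K)$, and it is contained in $f^{-1}(\widehat K)$.

On each such $M_j$ there is a locally bounded function $v_j$ with $dd^cv_j=f^*\omega$ off $f^{-1}(K)$. If $M_j$ is noncompact, solve this equation on all of $M_j$. If $M_j$ is compact, then $M_j\cap f^{-1}(K)$ is nonpolar, because $\widetilde Y$ has Green functions. It therefore carries a measure $\mu_j$ of mass $\int_{M_j}f^*\omega$ with bounded local potentials, and we solve $dd^cv_j=f^*\omega-\mu_j$.

For $u$ as in Step 1, apply the maximum principle to $u\circ f+v_j$ on $\widetilde Y$. This bounds $V_K$ on $Y$ by the oscillation of $v_j$ on $M_j\cap f^{-1}(\widehat K)$. Since there are finitely many $j$, the function $V_K$ is bounded on $\widehat K$. ∎

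For an embedded real analytic circle $\gamma$, take $\Sigma$ to be an annulus. By Step 3, each filling contains one of its two sides. So $\widehat\gamma$ is either $\gamma$, an irreducible curve with boundary $\gamma$, or a compact curve containing $\gamma$. This is the form of the conjecture stated in [LW].

## 6. Applications

### Single analytic discs

For $K\subset\mathbb P^n$, let $S_K$ be the set of unit vectors in $\mathbb C^{n+1}$ lying over $K$. For our sets $K$, the sequences of discs with bounded lifts in [DF] can be replaced by one extremal disc.

**Corollary 6.1.** *Let the compact set $K\subset\mathbb P^n$ lie in a complex curve. Then $x\in\widehat K$ if and only if there is a bounded holomorphic map $F:\mathbb D\to\mathbb C^{n+1}$ with $\inf|F|>0$ and $[F(0)]=x$, whose radial limits lie in $S_K$ almost everywhere. One can take $|F(0)|=1/C_K(x)$.*

*Proof.* Such a disc gives $|P(F(0))|\le\sup_{S_K}|P|$ for all homogeneous polynomials $P$, so $x\in\widehat K$.

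Conversely, for $x\in K$ take a constant disc. For $x\in\widehat K\setminus K$, choose $Y$ and $y$ attaining the minimum in Theorem A. Let $p:(\mathbb D,0)\to(\widetilde Y,y)$ be the universal covering. For any holomorphic lift $F_0$ of $f\circ p$ to $\mathbb C^{n+1}\setminus\{0\}$, the function $\log|F_0|+\psi_Y\circ p$ is harmonic. So there is a lift $F$ with
$$|F|=e^{-\psi_Y\circ p}.$$

The continuous function $\psi_Y\ge0$ equals $V_K\circ f$ off a discrete set, so it is bounded. The greatest harmonic minorant of $\psi_Y\circ p$ is invariant under deck transformations. It therefore descends to a minorant of the Green potential $\psi_Y$, and so it vanishes. By Littlewood's theorem, the radial limits of $|F|$ equal $1$ almost everywhere.

Finally, no radial limit of $f\circ p$ lies in $Y$. Otherwise, since $f$ is a finite map, the covering $p$ would have a radial limit in $\widetilde Y$, which is impossible. So the radial limits lie in $K$. ∎

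### Boundaries of positive holomorphic chains

Let $\Gamma=\sum n_j\Gamma_j$ be a finite sum of disjoint, oriented, embedded real analytic circles, with positive integer multiplicities. In $\mathbb P^n$, condition (i) below says that the reduced projective linking numbers of $\Gamma$ with algebraic hypersurfaces are at least $-\Lambda$ [HL2, Proposition 5.2]. Harvey and Lawson studied this projective version of the Alexander–Wermer theorem under a stability assumption [HL2, Theorem 6.1].

**Theorem 6.2.** *Let $(X,\omega)$ be a compact Hermitian manifold. Suppose that no $\Gamma_j$ lies in a compact irreducible curve of positive geometric genus. For $\Lambda\ge0$, the following are equivalent.*

(i) *$\int_\Gamma d^cu\ge-\Lambda$ for all smooth $\omega$-plurisubharmonic $u$.*

(ii) *$\Gamma$ bounds a positive holomorphic $1$-chain of area at most $\Lambda$.*

*Proof.* Stokes' theorem gives (ii)⇒(i).

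Assume (i). By the Hahn–Banach theorem and (5.1), there is $T\in\mathcal P_\Lambda$ with $\langle T,dd^cu\rangle=\int_\Gamma d^cu$ for all smooth $u$. Put $K=\bigcup\Gamma_j$. By Theorem C, we may assume that $T$ is carried by $K\cup A$, where $A$ is a curve of finite area in $X\setminus K$.

Let $\Sigma_j$ be an annulus complexifying $\Gamma_j$, and let $\Sigma_j^-$ be the side that induces the opposite orientation on $\Gamma_j$. Then $T+n_j[\Sigma_j^-]$ is pluriharmonic near $\Gamma_j$. In particular, $T$ has no mass on $K$, and its multiplicity is bounded.

Let $f:M\to\Sigma^*$ normalize the curve of Lemma 5.1, and lift the circles $\Gamma_j$ to $M$. Then $T=f_*(h[M])$, where $h\ge0$ is bounded and compactly supported. The function $h$ is harmonic off the circles, and $h+n_j\mathbf 1_{\Sigma_j^-}$ is harmonic near $\Gamma_j$. These statements hold first off a discrete set, and then everywhere by boundedness.

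Hence $dh$, defined off the circles, extends to a compactly supported harmonic $1$-form on $M$. It vanishes on noncompact components and on spheres. The remaining components are compact and contain none of the circles, so $h$ is constant on them.

Thus $h$ is locally constant off the circles and jumps by $n_j$ across $\Gamma_j$. Its integer part $\lfloor h\rfloor$ has the same jumps. The chain $f_*(\lfloor h\rfloor[M])\le T$ proves (ii). ∎

The genus hypothesis cannot be dropped. Embed $C=\mathbb C/\mathbb Z[i]$ as a plane cubic, and let $\Gamma=\mathbb R/\mathbb Z$. With $y\in(0,1)$ denoting the imaginary part, integration by parts gives
$$\int_\Gamma d^cu=\int_C(1-y)\,dd^cu .$$
So (i) holds for some $\Lambda$. However, $C\setminus\Gamma$ is connected, and by Bishop's theorem every other irreducible curve of finite area in $\mathbb P^2\setminus\Gamma$ also closes up to a compact curve. Hence $\Gamma$ bounds no holomorphic chain. Since $\Gamma$ is stable, this exception is also needed in [HL2, Theorem 6.1], as stated in the arXiv version.

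### Siu decomposition

Dinh, Nguyen and Nguyên [DNN] recently proved Siu's analyticity and decomposition theorems for positive pluriharmonic currents of any bidimension on compact Kähler manifolds. Their argument is cohomological and concerns currents without boundary. In bidimension $(1,1)$, Theorem B gives the following decomposition on every compact complex manifold.

**Corollary 6.3.** *A pluriharmonic current $T$ on a compact complex manifold has the form $\sum_j\lambda_j[C_j]+D$. Here the $C_j$ are at most countably many compact curves, the $\lambda_j$ are positive constants, and $D$ is pluriharmonic and charges no set of finite $\mathcal H^2$ measure.*

*Proof.* By Theorem B and compactness, each $T^{(c)}$ is pluriharmonic. By Lemma 2.3, $T-T^{(c)}=(\nu-c)^+[E]$ is supported on a compact curve. Its multiplicity is bounded and harmonic on the regular part, hence constant on each irreducible component. Let $c\to0$. ∎
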